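\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Yau's conjecture and weighted homogeneity]{Yau's conjecture on vector fields of negative weight and a characterization of weighted homogeneity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Yau's conjecture that the moduli algebra of an isolated weighted homogeneous hypersurface singularity has no derivation of negative weight. This is Halperin's conjecture for Jacobian rings. The proof applies in every dimension and to all weights. It also shows that the derivations of weight zero are spanned by the Euler fields of the Thom--Sebastiani summands. We then prove that an arbitrary isolated hypersurface singularity is weighted homogeneous if and only if its singular scheme carries a non-degenerate vector field, and that weighted homogeneity can be read from the abstract Yau algebra. The main step is an elimination property of partial derivatives, proved by symplectic geometry.
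\end{abstract}
\maketitle

\section{The conjecture and the characterization}

The singular locus of an isolated hypersurface singularity is a point, but as a scheme it determines the germ \cite{MY}. Yau conjectured that, when the germ is weighted homogeneous, this scheme has no vector field of negative weight. We prove the conjecture and determine the fields of weight zero. We then show that the vector fields on the singular scheme detect weighted homogeneity.

Let $\OO=\C\{z_1,\ldots,z_n\}$, with maximal ideal $\m$, and write $\partial_i=\partial/\partial z_i$. Let $f\in\m^2$ have an isolated critical point, let $(X,0)$ be the germ $f=0$, and put
\[
 J=(\partial_1f,\ldots,\partial_nf),\qquad I=(f)+J,\qquad A=\OO/I,\qquad L=\Der_\C(A).
\]
Here $A$ is the \emph{moduli algebra}, $\operatorname{Spec}A$ is the \emph{singular scheme}, and the Lie algebra $L$ of its vector fields is the \emph{Yau algebra}. Every element of $L$ preserves the nilradical $\m_A$ of $A$. Its \emph{linear part} is its action on $\m_A/\m_A^2$, and it is \emph{non-degenerate} if this action is invertible.

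Suppose that $f$ is a polynomial of weight $1$ for positive rational weights $w_1,\ldots,w_n$. By Saito \cite{Saito}, one may always arrange that $w_i\le\frac12$. Then $I=J$ and $A$ is graded. We have $L=\bigoplus_kL_k$, where $L_k$ consists of the derivations that raise weights by $k$. The Euler field $E=\sum_iw_iz_i\partial_i$ lies in $L_0$. The first assertion below is Yau's conjecture.

\begin{theorem}\label{thm:yau}
Let $f$ be a polynomial with an isolated critical point, weighted homogeneous of weight $1$ for weights $0<w_i\le\frac12$.
\begin{enumerate}
\item\label{item:neg} $L_k=0$ for every $k<0$.
\item\label{item:zero} Suppose $f\in\m^3$. After a polynomial change of coordinates preserving the weights, the variables fall into disjoint groups such that
\[
 f=F_1+\cdots+F_r,\qquad L_0=\C E_1\oplus\cdots\oplus\C E_r.
\]
Here $F_\nu$ involves only the $\nu$th group, and $E_\nu$ is the sum of the fields $w_iz_i\partial_i$ over that group.
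\item\label{item:ideal} In the situation of \eqref{item:zero}, every nonconstant weighted homogeneous polynomial of weight at most $1$ whose partial derivatives lie in $J$ is a linear combination of $F_1,\ldots,F_r$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:char}
Let $f\in\m^3$ be any germ with an isolated critical point. The following are equivalent:
\begin{enumerate}
\item\label{item:wh} $(X,0)$ is weighted homogeneous.
\item\label{item:nondeg} The singular scheme carries a non-degenerate vector field.
\item\label{item:lie} Either $\dim L=1$, or $L$ has zero center and has a Cartan subalgebra consisting of $\ad$-diagonalizable elements.
\end{enumerate}
In particular, whether $(X,0)$ is weighted homogeneous depends only on the isomorphism class of the Lie algebra $L$.
\end{theorem}

The hypothesis $f\in\m^3$ is a normalization. Splitting off a non-degenerate quadratic form in separate variables affects neither $A$ nor weighted homogeneity.

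A field tangent to $X$ induces an element of $L$, but not every element arises in this way. For example, if $f=x^3+g(y)$ with $g\in\m^3$, then $x\partial_x$ is a field on the singular scheme, whether or not $g$ is weighted homogeneous. This also shows that a single nonzero eigenvalue would not suffice in Theorem~\ref{thm:char}\eqref{item:nondeg}.

Yau's conjecture was proved in at most three variables by Chen, Xu and Yau \cite{CXY}, and in four variables by Chen \cite{Chen}. In more variables, the earlier results known to us restrict the weights: the smallest must be at least half the largest \cite{YZ}, or the degree must be large compared with them \cite{CYZ}. The conjecture is the case of Jacobian rings in Halperin's conjecture, which predicts that no positively graded Artinian complete intersection has a derivation of negative weight; see \cite{Meier}. We do not prove the latter for general complete intersections. For equal weights, parts \eqref{item:zero} and \eqref{item:ideal} of Theorem~\ref{thm:yau} are known from the theory of forms with a given Jacobian ideal \cite{Harrison,UY,Wang}.

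The conjecture is tied to the problem of recognizing weighted homogeneity from vector fields. Saito \cite{Saito} proved that $(X,0)$ is weighted homogeneous exactly when $f\in J$. Xu and Yau \cite{XY} showed that a positive grading of $A$ suffices, and gave a sufficient condition on $L$ as a graded Lie algebra and $A$-module. Machado and Seade \cite{MS1} conjectured that a non-degenerate field tangent to $X$ suffices, and Liu and Zhang \cite{LZ1,LZ2} completed the proof. For arbitrary reduced germs, Machado and Seade \cite{MS2} proved that weighted homogeneity is equivalent to the existence of a tangent field whose spectrum lies in an open half-plane bounded by a line through $0$. Condition \eqref{item:nondeg} of Theorem~\ref{thm:char} requires neither tangency to $X$ nor positivity of the spectrum, and condition \eqref{item:lie} uses only the bracket of $L$.

The proof has three steps. First we show that, for any division of the variables into two groups $x$ and $y$, the $x$-derivatives of $f$ generate an ideal containing no nonzero function of $y$. Next we observe that a field of negative weight would produce such a function, and so would a nilpotent field of weight zero. Finally, we decompose an arbitrary $f$ under a maximal torus of $L$ and construct a positive grading from its components.

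\section{From an isolated critical point to elimination}

\begin{lemma}\label{lem:elim}
Let $f\in\C[x_1,\ldots,x_p,y_1,\ldots,y_q]$ vanish to order at least three at $0$ and have no other critical point. Then
\[
 (\partial f/\partial x_1,\ldots,\partial f/\partial x_p)\cap\C[y]=0.
\]
\end{lemma}

Geometrically, $f(\,\cdot\,,y)$ has a critical point for general $y$. The polynomials $xy$ and $xy^2$ show that neither hypothesis can be omitted.

\begin{proof}
We may assume $p,q\ge1$. For $b\in\C^q$, expand
\begin{equation}\label{eq:expand}
 f(x,\varepsilon b)=\varphi(x)+\varepsilon\sum_{l=1}^qb_l\theta_l(x)+\varepsilon^2R(x,\varepsilon,b),
\end{equation}
where $\varphi(x)=f(x,0)$ and $\theta_l(x)=(\partial f/\partial y_l)(x,0)$. Write $\nabla$ for the gradient in $x$. By hypothesis, $\nabla\theta_l(0)=0$ for every $l$, and the only common zero of $\nabla\varphi$ and $\theta=(\theta_1,\ldots,\theta_q)$ is $x=0$.

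Let $W\subset\C^p\times\C^p\times\C$ be the closure of
\[
 \{(x,\xi,\varepsilon):\ \varepsilon\ne0,\ \varepsilon\xi=\nabla\varphi(x)\}.
\]
It is irreducible of dimension $p+1$ and contains the line $x=\xi=0$. Put $W_0=W\cap\{\varepsilon=0\}$ and $\alpha=\sum_i\xi_i\,dx_i$.

We first show that the pullback of $\alpha$ to any irreducible variety $T$ mapping to $W_0$ vanishes at a general point of $T$. This is a classical property of limits of graphs of differentials (compare \cite{Kashiwara}), and we recall the proof. Take a resolution $\widetilde W\to W$ on which the components of $\{\varepsilon=0\}$ are smooth, and let $D$ be one of them. Near a general point of $D$, choose analytic coordinates $(s,v_1,\ldots,v_p)$ with $\varepsilon=s^m$, $m\ge1$. Then
\[
 d\varphi=s^m\alpha.
\]
Thus $\varphi$ has a constant value $c$ on $D$, and $\partial\varphi/\partial s$ is divisible by $s^m$. It follows that $\varphi-c$ is divisible by $s^{m+1}$, so the coefficients of $dv_1,\ldots,dv_p$ in $\alpha$ are divisible by $s$. Hence $\alpha$ restricts to zero on $D$. Some component of $T\times_W\widetilde W$ dominates $T$ and maps into one of the divisors $D$. Generic smoothness now gives the assertion.

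Suppose that a nonzero $h\in\C[y]$ lies in the ideal of the statement. Let $h_d$ be its nonzero homogeneous part of lowest degree. Then
\[
 h(\varepsilon b)=\varepsilon^dH(\varepsilon,b),\qquad H(0,b)=h_d(b),
\]
for a polynomial $H$. Choose $b^0$ with $h_d(b^0)\ne0$. Let $Z\subset W\times\C^q$ be defined by the $p$ equations
\begin{equation}\label{eq:Z}
 \xi+\sum_lb_l\nabla\theta_l(x)+\varepsilon\nabla R(x,\varepsilon,b)=0.
\end{equation}
The point $P=(0,0,0,b^0)$ belongs to $Z$, because $\nabla\theta_l(0)=0$. Let $T$ be an irreducible component of $Z$ through $P$. Then
\[
 \dim T\ge(p+1+q)-p=q+1.
\]

Multiplying \eqref{eq:Z} by $\varepsilon$ and using \eqref{eq:expand}, we obtain $\nabla f(x,\varepsilon b)=0$ on $Z$. Therefore $\varepsilon^dH=0$ on $Z$. Since $H(P)\ne0$ and $T$ is irreducible, $\varepsilon$ vanishes on $T$. Consequently
\begin{equation}\label{eq:T}
 \nabla\varphi(x)=0,\qquad \xi=-\sum_lb_l\nabla\theta_l(x)\qquad\text{on }T.
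\end{equation}

Consider the map $\psi=(b,\theta(x))$ from $T$ to $\C^q\times\C^q$, with coordinates $(b,\eta)$ on the target. On its fiber over $(b^0,0)$, both $\nabla\varphi$ and $\theta$ vanish. Thus $x=0$, and then $\xi=0$ by \eqref{eq:T}. This fiber is the single point $P$. Hence $\psi$ is generically finite onto its image, and is an immersion at a general point of $T$.

By \eqref{eq:T} and the first part of the proof,
\[
 \psi^*\Bigl(\sum_lb_l\,d\eta_l\Bigr)=\sum_lb_l\,d\theta_l=-\alpha=0
\]
on a dense open subset of $T$. At a general point, the image of $d\psi$ is therefore isotropic for the symplectic form $\sum_ldb_l\wedge d\eta_l$. This gives $\dim T\le q$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:triangular}
Let $f\in\C[z_1,\ldots,z_n]$ vanish to order at least three at $0$ and have no other critical point. If a polynomial $g$ satisfies
\[
 \partial_ig\in(\partial_{i+1}f,\ldots,\partial_nf)\qquad(1\le i\le n),
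\]
then $g$ is constant.
\end{lemma}

\begin{proof}
Otherwise let $i$ be the largest index with $\partial_ig\ne0$. Then $g$, and hence $\partial_ig$, belongs to $\C[z_1,\ldots,z_i]$. This contradicts Lemma~\ref{lem:elim} with $y=(z_1,\ldots,z_i)$ and $x=(z_{i+1},\ldots,z_n)$.
\end{proof}

\section{From elimination to the weights of vector fields}

For an ambient vector field $\delta$ and a function $g$, we have
\begin{equation}\label{eq:comm}
 \partial_i(\delta g)=\delta(\partial_ig)+[\partial_i,\delta]g.
\end{equation}
Taking $g=f$ shows that $\delta$ preserves $J$ if and only if all partial derivatives of $\delta f$ lie in $J$. The same holds with $I$ in place of $J$.

\begin{proof}[Proof of Theorem~\ref{thm:yau}]
We first remove the variables of weight $\frac12$. Denote them by $z'$ and the others by $z''$. Then
\[
 f=Q(z')+\sum_iz'_i\,l_i(z'')+g(z''),
\]
where $Q$ is a quadratic form and $l_i,g\in\m^2$. The form $Q$ is non-degenerate, since its kernel, placed in $z''=0$, consists of critical points of $f$. Completing the square preserves the weights and identifies $A$ with the graded moduli algebra of a polynomial in $z''$. If no variables remain, then $L=0$. We may therefore assume
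\[
 0<w_1\le\cdots\le w_n<\tfrac12.
\]
Then $f\in\m^3$, and $0$ is its only critical point by homogeneity. If $f\in\m^3$ from the start, no variable has been removed.

Work in $S=\C[z]$, so that $A=S/J$. Nonzero homogeneous elements of $J$ have weight greater than $\frac12$. Hence every nonzero homogeneous field with coefficients in $J$ has positive weight. For $k\le0$, we can thus identify $L_k$ with the space of polynomial fields of weight $k$ that preserve $J$. Moreover, the partial derivatives of $f$ form a regular sequence, so a field annihilating $f$ has coefficients in $J$. Therefore
\begin{equation}\label{eq:inj}
 \delta f=0\ \Longrightarrow\ \delta=0\qquad\text{for every field $\delta$ of weight at most $0$.}
\end{equation}

\emph{Negative weights.}
Let $g$ be homogeneous of weight less than $1$, with partial derivatives in $J$. Then $\partial_ig$ has weight less than $1-w_i$, whereas $\partial_jf$ has weight $1-w_j\ge1-w_i$ for $j\le i$. Hence $\partial_ig\in(\partial_{i+1}f,\ldots,\partial_nf)$, and $g$ is constant by Lemma~\ref{lem:triangular}.

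For $\delta\in L_k$ with $k<0$, this applies to $g=\delta f$. Since $g\in J$, it is zero, and $\delta=0$ by \eqref{eq:inj}. This proves part \eqref{item:neg}.

\emph{Semisimplicity in weight zero.}
Let $g$ be homogeneous of weight $1$, with partial derivatives in $J$. By \eqref{eq:inj}, there is a unique field $\xi_i$ of weight $-w_i$ with $\xi_if=\partial_ig$. Put
\begin{equation}\label{eq:delta}
 \delta=\sum_iw_iz_i\xi_i.
\end{equation}
Then $\delta f=Eg=g$, so $\delta\in L_0$. Again by \eqref{eq:inj}, every $\delta\in L_0$ is obtained in this way, from $g=\delta f$.

Let $a$ be the endomorphism $\partial_i\mapsto\xi_i(0)$ of the space of constant fields. It preserves each weight space. By \eqref{eq:delta}, the linear part of $\delta$ on the variables of weight $w$ is $w$ times the transpose of the corresponding block of $a$.

Suppose that this linear part is nilpotent. Then so is $a$. After a linear change of coordinates within each weight, $\xi_i(0)$ involves only the $\partial_j$ with $j>i$. The nonconstant terms of $\xi_i$ involve only the $\partial_j$ with $w_j>w_i$. Lemma~\ref{lem:triangular} gives $g=0$, and hence $\delta=0$.

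An element of $L_0$ preserves the finite-dimensional weight spaces of $S$. Its semisimple and nilpotent parts are derivations of weight zero preserving $J$, so they belong to $L_0$. We have just shown that the nilpotent part is zero. Thus all elements of $L_0$ are semisimple, and $L_0$ is abelian \cite[\S8.1]{Hum}. Choose homogeneous coordinates that are common eigenvectors. Every $\delta\in L_0$ then has the form
\[
 \delta=\sum_i\sigma_i(\delta)\,w_iz_i\partial_i.
\]
The linear map $\sigma\colon L_0\to\C^n$ is injective, and $\sigma(E)=(1,\ldots,1)$.

\emph{The decomposition.}
Let $\delta,\delta'\in L_0$, and let $\xi_i$ and $a$ be attached to $g=\delta f$. Comparing linear parts in \eqref{eq:delta}, we see that $a$ is diagonal with entries $\sigma_i(\delta)$. The field
\[
 \delta''=\sum_i\sigma_i(\delta')\,w_iz_i\xi_i
\]
has weight zero and satisfies $\delta''f=\delta'g$. By \eqref{eq:comm}, the partial derivatives of $\delta'g$ lie in $J$. Hence $\delta''\in L_0$, and its linear part gives
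\begin{equation}\label{eq:product}
 \delta''f=\delta'\delta f,\qquad \sigma_i(\delta'')=\sigma_i(\delta')\,\sigma_i(\delta).
\end{equation}
This is a weighted form of the multiplication in Harrison's center of a homogeneous form \cite{Harrison}.

It follows that $\sigma(L_0)$ is a unital subalgebra of $\C^n$. It is therefore spanned by the indicator vectors of the blocks of a partition of $\{1,\ldots,n\}$. The corresponding fields $E_1,\ldots,E_r$ form a basis of $L_0$. By \eqref{eq:product}, $E_\mu E_\nu f=0$ for $\mu\ne\nu$. As the weights are positive, no monomial of $f$ involves two different blocks. This proves part \eqref{item:zero}, with $F_\nu=E_\nu f$.

Finally, a polynomial as in part \eqref{item:ideal} cannot have weight less than $1$, by the argument for negative weights. It therefore equals $\delta f$ for some $\delta\in L_0$, by \eqref{eq:delta}, and so is a linear combination of the $F_\nu$.
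\end{proof}

\section{From a non-degenerate field to a positive grading}

In this section $f\in\m^3$ is an arbitrary germ with an isolated critical point, so that $I\subset\m^2$. For $n=1$ the germ is weighted homogeneous; for $n\ge2$ it is reduced. We use two results about isolated hypersurface singularities:
\begin{itemize}
\item $(X,0)$ is weighted homogeneous if and only if $f\in J$ \cite{Saito}.
\item The Lie algebra $L$ is solvable \cite{Yau}; see also \cite{Per}.
\end{itemize}
The next lemma is a form of Saito's argument for the positivity of weights.

\begin{lemma}\label{lem:positive}
Let $g\in\C[[z]]$ have order at least three, and suppose that no coordinate axis lies in its critical locus. Suppose that $\sum_iu_iz_i\partial_ig=cg$, with $u_i,c\in\C$. If $c=0$, then all $u_i$ vanish. If $c\ne0$, then $\operatorname{Re}(u_i/c)>0$ for every $i$.
\end{lemma}

\begin{proof}
For each $i$, the series $g$ contains a monomial $z_i^kz_j$ with $k\ge2$, where $j=i$ is allowed. Thus $ku_i+u_j=c$. If $c=0$, choosing $|u_i|$ maximal shows that this maximum is zero.

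Otherwise assume $c=1$, and let $\lambda$ and $\Lambda$ be the minimum and maximum of the $\operatorname{Re}u_i$. If $\lambda\le0$, an index attaining the minimum gives $\Lambda\ge1-2\lambda>0$. An index attaining the maximum then gives $\lambda\le1-2\Lambda\le4\lambda-1$. This contradicts $\lambda\le0$.
\end{proof}

\begin{lemma}\label{lem:nondeg}
If $L$ contains a non-degenerate element, then $(X,0)$ is weighted homogeneous.
\end{lemma}

\begin{proof}
Suppose that it is not. We begin by showing that
\begin{equation}\label{eq:nilp}
 \xi f\in(f)\ \Longrightarrow\ \xi(0)=0\text{ and the linear part of $\xi$ is nilpotent.}
\end{equation}
Such a field preserves $I$ by \eqref{eq:comm}, so it vanishes at $0$. Its formal semisimple part is diagonal in suitable formal coordinates and preserves the completed ideal $(f)$. This ideal contains every weight component of $f$, and one of them generates it. By Lemma~\ref{lem:positive}, the eigenvalues of $\xi$ either all vanish or lie in an open half-plane bounded by a line through $0$. In the second case the germ is weighted homogeneous by \cite[Theorem~1]{MS2}. This proves \eqref{eq:nilp}.

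The identity component of $\operatorname{Aut}A$ is a connected solvable algebraic group with Lie algebra $L$. Let $\ft$ be the Lie algebra of a maximal torus. Choose an $L$-stable full flag in $\m_A/\m_A^2$, and choose eigenvectors of $\ft$ in $\m_A$ that give an adapted basis. Lifting them to $\OO$ gives coordinates with the following properties. Each $t\in\ft$ lifts to a field
\[
 t=\sum_iu_i(t)\,z_i\partial_i,\qquad u_i\in\ft^*,
\]
that preserves $I$. The linear parts of all elements of $L$ are simultaneously triangular, and each has the same diagonal as an element of $\ft$. Since $L$ contains a non-degenerate element, every $u_i$ is nonzero.

By finite determinacy, we may replace $f$ by a Taylor polynomial of high order, without changing $I$ or the isomorphism class of the germ. Write $f=\sum_{\nu\in\ft^*}f_\nu$, where $tf_\nu=\nu(t)f_\nu$. The ideal $I$ contains the weight components of its elements, so $\partial_if_\nu\in I$. Choose fields $\xi_{\nu,i}$ with
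\[
 \partial_if_\nu\equiv\xi_{\nu,i}f\pmod f,\qquad\text{and put}\qquad a^\nu_{ij}=(\xi_{\nu,i}z_j)(0).
\]
Applying \eqref{eq:nilp} to $\partial_i-\sum_\nu\xi_{\nu,i}$ shows that $\sum_\nu a^\nu$ is the identity matrix.

For $t\in\ft$, consider the field $\eta_{\nu,t}=\sum_iu_i(t)z_i\xi_{\nu,i}$. It satisfies
\[
 \eta_{\nu,t}f\equiv\nu(t)f_\nu\pmod f,
\]
so it preserves $I$ by \eqref{eq:comm}. Its linear part has entries $u_i(t)a^\nu_{ij}$. Since no $u_i$ is zero, the matrices $a^\nu$ are simultaneously triangular. If $\nu(t)=0$, then $u_i(t)a^\nu_{ii}=0$ by \eqref{eq:nilp}. Hence
\begin{equation}\label{eq:line}
 a^\nu_{ii}\ne0\ \Longrightarrow\ \nu\text{ is a nonzero multiple of }u_i.
\end{equation}

Let $\ell\subset\ft^*$ be a line spanned by some $u_i$. As $\sum_\nu a^\nu_{ii}=1$, we can choose $\nu=\nu_\ell$ with $a^\nu_{ii}\ne0$; it spans $\ell$. Choose $t$ with $\nu(t)=1$, and let $t_\ell\in\ft$ have the same diagonal as $\eta_{\nu,t}$:
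\[
 u_j(t_\ell)=u_j(t)\,a^\nu_{jj}\qquad(1\le j\le n).
\]
For $u_j\notin\ell$, we have $a^\nu_{jj}=0$ by \eqref{eq:line}, and so $u_j(t_\ell)=0$. For $u_j\in\ell$, the same equation gives $a^\nu_{jj}=\nu(t_\ell)$. In particular, this common value equals $a^\nu_{ii}$ and is nonzero. Summing over the lines $\ell$, put
\[
 g=\sum_\ell f_{\nu_\ell},\qquad e=\sum_\ell\frac{t_\ell}{\nu_\ell(t_\ell)}.
\]
Then $eg=g$, and every $u_j(e)$ is nonzero. Moreover, $\sum_\ell a^{\nu_\ell}$ is triangular with nonzero diagonal entries. By Nakayama's lemma, $I$ is generated by $f$ and the partial derivatives of $g$.

For $\nu\ne0$, the identity $\nu(t)f_\nu=\sum_iu_i(t)z_i\partial_if_\nu$ shows that $f_\nu\in\m I$. Hence
\[
 f\equiv f_0\pmod{\m I},\qquad I=(f_0,\partial_1g,\ldots,\partial_ng).
\]
Since $ef_0=0$ and every $u_j(e)$ is nonzero, $f_0$ vanishes on each coordinate axis. The ideal $I$ is $\m$-primary, so no axis lies in the critical locus of $g$. Lemma~\ref{lem:positive} gives $\operatorname{Re}u_j(e)>0$ for all $j$, and therefore $f_0=0$. Thus $f\in\m I$, which implies $f\in J$. Saito's theorem now contradicts our assumption.
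\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Lemma~\ref{lem:nondeg} gives \eqref{item:nondeg}$\Rightarrow$\eqref{item:wh}.

Assume \eqref{item:wh}, and take $f$ weighted homogeneous of weight $1$. For each $i$ it contains a monomial $z_i^kz_j$ with $k\ge2$, so $w_i<\frac12$. By Theorem~\ref{thm:yau}, $L_0$ is abelian and consists of semisimple derivations. It is its own normalizer, because $\ad E$ acts on $L_k$ as multiplication by $k$. Thus it is a Cartan subalgebra of the required kind.

The algebra $A$ is a complete intersection, so its socle is one-dimensional. If $\m_A^2=0$, then $A=\C[z]/(z^2)$ and $\dim L=1$. Otherwise the socle lies in $\m_A^2$. No coordinate $z_j$ then belongs to the socle, so $z_jE\ne0$ in $L$. A central element $t$ of $L$ lies in $L_0$ and is diagonal in the coordinates of Theorem~\ref{thm:yau}. The equations
\[
 0=[t,z_jE]=t(z_j)E
\]
force all its eigenvalues to vanish. Hence the center is zero, proving \eqref{item:lie}.

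Finally, assume \eqref{item:lie}. If $s\in\m_A$ is a nonzero socle element, then $s\partial_1,\ldots,s\partial_n$ are linearly independent elements of $L$, since $I\subset\m^2$. Thus $\dim L\ge n$. If $\dim L=1$, then $n=1$, and $z\partial_z$ is non-degenerate.

In the other case, let $\ft$ be the given Cartan subalgebra. It is nonzero and abelian, and it is its own centralizer. The nilpotent part of an element of $\ft$ has zero adjoint action, so it is zero. Thus $\ft$ consists of semisimple derivations. Choose coordinates in which it is diagonal. Let $x_1,\ldots,x_p$ be those of nonzero weight, and $y_1,\ldots,y_q$ those of weight zero. Then $p\ge1$. If $q=0$, a general element of $\ft$ is non-degenerate, as required.

Suppose $q\ge1$. For $t\in\ft$, the derivation $y_jt$ is nilpotent and commutes with $\ft$, so it is zero. Hence $x_iy_j\in I$ for all $i,j$. As $\m I\subset\m^3$, these monomials extend to a minimal system of generators of $I$, consisting of eigenvectors of $\ft$.

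Choose $t\in\ft$ whose eigenvalue on each $x_i$ has nonzero real part. Divide the coordinates according to whether this real part is positive, negative or zero, obtaining three coordinate subspaces. The $x_iy_j$ vanish on all three. Every other generator vanishes on at least two of them, by its weight. On each subspace, the generators must define an isolated point, so their number there is at least its dimension. Since $I$ can be generated by $n+1$ elements, we obtain
\[
 pq+p+q\le n+1=p+q+1.
\]
Thus $p=q=1$. The ideal $I$ contains $xy$ and is stable under $\ft$, so it has the form $(xy,x^a,y^b)$. But then $y\partial_y\in L$ commutes with $\ft$ and does not belong to it. This contradiction proves \eqref{item:lie}$\Rightarrow$\eqref{item:nondeg}.
\end{proof}

The two theorems together give Halperin's conjecture for every grading of a moduli algebra.

\begin{corollary}\label{cor:halperin}
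Let $A$ be the moduli algebra of an isolated hypersurface singularity. For any grading $A=\bigoplus_{d\ge0}A_d$ with $A_0=\C$, there is no nonzero derivation of negative degree.

Consequently, let $F$ be a simply connected finite complex whose cohomology ring $H^*(F;\C)$ is concentrated in even degrees and is isomorphic, as an algebra, to a moduli algebra. Then the rational Serre spectral sequence of every orientable fibration with fiber $F$ degenerates at the second page.
\end{corollary}

\begin{proof}
We may assume $A\ne\C$ and $f\in\m^3$. The derivation that multiplies $A_d$ by $d$ is non-degenerate, so the germ is weighted homogeneous by Theorem~\ref{thm:char}. By Theorem~\ref{thm:yau}, $L$ is the sum of $L_0$ and the ideal $\bigoplus_{k>0}L_k$, which consists of nilpotent derivations. Hence $L_0$ is the Lie algebra of a maximal torus of $\operatorname{Aut}A$. After conjugation, the grading derivation is $\sum_\nu c_\nu E_\nu$, and all $c_\nu$ are positive.

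Let $A^{(\nu)}$ be the moduli algebra of $F_\nu$. Then $A=\bigotimes_\nu A^{(\nu)}$, and
\[
 \Der A=\bigoplus_\nu\Bigl(\Der A^{(\nu)}\otimes\bigotimes_{\mu\ne\nu}A^{(\mu)}\Bigr).
\]
On each factor, the given grading is a positive multiple of the weight grading. Theorem~\ref{thm:yau} shows that every summand has only nonnegative degrees.

For the last assertion we use the standard argument of \cite{Meier}. With complex coefficients, the first nonzero differential would induce a nonzero derivation of negative degree of $H^*(F;\C)$. Since $F$ has no odd cohomology, this derivation would have even degree, which the first assertion excludes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Chen} H.~Chen, \emph{On negative weight derivations of the moduli algebras of weighted homogeneous hypersurface singularities}, Math. Ann. \textbf{303} (1995), 95--107.

\bibitem{CXY} H.~Chen, Y.-J.~Xu and S.~S.-T.~Yau, \emph{Nonexistence of negative weight derivation of moduli algebras of weighted homogeneous singularities}, J. Algebra \textbf{172} (1995), 243--254.

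\bibitem{CYZ} H.~Chen, S.~S.-T.~Yau and H.~Zuo, \emph{Non-existence of negative weight derivations on positively graded Artinian algebras}, Trans. Amer. Math. Soc. \textbf{372} (2019), 2493--2535.

\bibitem{Harrison} D.~K.~Harrison, \emph{A Grothendieck ring of higher degree forms}, J. Algebra \textbf{35} (1975), 123--138.

\bibitem{Hum} J.~E.~Humphreys, \emph{Introduction to Lie Algebras and Representation Theory}, Graduate Texts in Mathematics 9, Springer, 1972.

\bibitem{Kashiwara} M.~Kashiwara, \emph{$B$-functions and holonomic systems}, Invent. Math. \textbf{38} (1976), 33--53.

\bibitem{LZ1} J.~Liu and X.~Zhang, \emph{Criteria for weighted homogeneity via logarithmic vector fields}, arXiv:2606.29886.

\bibitem{LZ2} J.~Liu and X.~Zhang, \emph{Criteria of isolated weighted homogeneous hypersurface singularities using logarithmic vector fields}, arXiv:2606.29891.

\bibitem{MS1} D.~da~Silva Machado and J.~Seade, \emph{Generic vector fields on isolated complex hypersurface germs}, arXiv:2605.09210.

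\bibitem{MS2} D.~da~Silva Machado and J.~Seade, \emph{A geometric characterization of weighted homogeneity for reduced complex analytic germs}, arXiv:2611.16268.

\bibitem{MY} J.~N.~Mather and S.~S.-T.~Yau, \emph{Classification of isolated hypersurface singularities by their moduli algebras}, Invent. Math. \textbf{69} (1982), 243--251.

\bibitem{Meier} W.~Meier, \emph{Rational universal fibrations and flag manifolds}, Math. Ann. \textbf{258} (1982), 329--340.

\bibitem{Per} A.~Perepechko, \emph{On solvability of the automorphism group of a finite-dimensional algebra}, J. Algebra \textbf{403} (2014), 445--458.

\bibitem{Saito} K.~Saito, \emph{Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen}, Invent. Math. \textbf{14} (1971), 123--142.

\bibitem{UY} K.~Ueda and M.~Yoshinaga, \emph{Logarithmic vector fields along smooth divisors in projective spaces}, Hokkaido Math. J. \textbf{38} (2009), 409--415.

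\bibitem{Wang} Z.~Wang, \emph{On homogeneous polynomials determined by their Jacobian ideal}, Manuscripta Math. \textbf{146} (2015), 559--574.

\bibitem{XY} Y.-J.~Xu and S.~S.-T.~Yau, \emph{Micro-local characterization of quasi-homogeneous singularities}, Amer. J. Math. \textbf{118} (1996), 389--399.

\bibitem{Yau} S.~S.-T.~Yau, \emph{Solvability of Lie algebras arising from isolated singularities and nonisolatedness of singularities defined by $sl(2,\C)$ invariant polynomials}, Amer. J. Math. \textbf{113} (1991), 773--778.

\bibitem{YZ} S.~S.-T.~Yau and H.~Zuo, \emph{Derivations of the moduli algebras of weighted homogeneous hypersurface singularities}, J. Algebra \textbf{457} (2016), 18--25.

\end{thebibliography}

\end{document}
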